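\documentclass[12pt,a4paper]{amsart}
\usepackage{amsmath,amssymb,amsthm}
\usepackage[margin=1.1in]{geometry}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem*{symthm}{Symmetry Theorem}
\theoremstyle{remark}
\newtheorem{remark}[theorem]{Remark}
\numberwithin{equation}{section}
\newcommand{\Z}{\mathbb Z}
\newcommand{\E}{\mathbb E}
\newcommand{\Prob}{\mathrm{Prob}}
\newcommand{\cL}{\mathcal L}
\newcommand{\eps}{\varepsilon}
\newcommand{\la}{\lambda}

\title[Phase separation in the disordered ASEP]{Phase separation in the disordered ASEP via color-position symmetry}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

\begin{abstract}
We study the asymmetric simple exclusion process with bounded i.i.d.\ bond rates. For every asymmetry and every nontrivial law of the rates, we prove that there is an interval of densities on which the flux is constant and which carries no stationary measure. This is the phase separation predicted by Tripathy and Barma. If the smallest rate has positive probability, we also show that the current exceeds its limit by an amount of order $1/\log t$. The flat segment was known in the totally asymmetric case only, and the other statements appear to be new in that case too. Color-position symmetry takes the place of last passage percolation in the proof.
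\end{abstract}

\maketitle

\section{Introduction}

The prediction that quenched disorder splits a driven lattice gas into two phases goes back to Tripathy-Barma \cite{TB}, who found it by simulations and mean-field arguments. We begin with the model and with their picture.

Fix $q\in[0,1)$ and positive numbers $r=\{r_x\}_{x\in\Z}$. Particles occupy sites of $\Z$, at most one per site, and we write $\eta(x)\in\{0,1\}$ for the occupation of $x$. By the \emph{bond} $x$ we mean the pair $(x,x+1)$. A particle jumps across the bond $x$ to the right with rate $r_x$ and to the left with rate $qr_x$, provided that the target site is empty. This is the inhomogeneous ASEP, and $q=0$ gives the TASEP. We take the $r_x$ to be independent and identically distributed, and we assume that
\begin{equation}\label{eq:law}
r_0 \text{ is bounded},\qquad \operatorname{ess\,inf} r_0=1,\qquad \Prob(r_0>1)>0 .
\end{equation}
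The middle condition only fixes the unit of time. Let $N_t$ be the net number of particles that cross the bond $0$ by time $t$, and set $\gamma:=1-q$.

For $r_x\equiv1$ there is a stationary measure of every density $\rho$, and its current is $\gamma\rho(1-\rho)$. Under \eqref{eq:law} there are arbitrarily long stretches of rates close to $1$, so the current cannot exceed $\gamma/4$. According to \cite{TB}, this value is attained on a whole interval of densities around $1/2$. A system with such a density has no homogeneous steady state: it becomes dense behind the slow stretches and dilute in front of them. Krug \cite{Kr} studied the resulting coarsening by scaling arguments, in which the logarithmic length of the longest slow stretch governs the approach to the limit.

The rigorous results that we know of concern the flux $f(\rho)$, which is the long time current at density $\rho$. Its existence was proved by Sepp\"al\"ainen \cite{Se} for the TASEP, and by Bahadoran-Guiol-Ravishankar-Saada \cite{BGRS} for general attractive systems. For the TASEP, Bahadoran-Bodineau \cite{BB} obtained a flat segment of $f$ for dilute disorder under a tail assumption, and Sly \cite{Sl} obtained it for general disorder. Both proofs use last passage percolation, which does not describe the process when $q>0$.

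For $\delta>0$, let $\Omega_\delta$ be the set of configurations such that
$$
\liminf_{n\to\infty}\frac1n\sum_{x=-n+1}^{0}\eta(x)>\frac12-\delta,\qquad
\limsup_{n\to\infty}\frac1n\sum_{x=1}^{n}\eta(x)<\frac12+\delta .
$$
It contains the step initial condition, as well as every configuration with a density in $(\frac12-\delta,\frac12+\delta)$. Our main result is the following.

\begin{theorem}\label{th:main}
Assume \eqref{eq:law}. There exist $\delta,c>0$, depending only on $q$ and the law of $r_0$, such that for almost every $r$ and every initial condition from $\Omega_\delta$ we have, almost surely,
\begin{equation}\label{eq:main}
\lim_{t\to\infty}\frac{N_t}{t}=\frac\gamma4,\qquad
\liminf_{t\to\infty}\,\Bigl(\frac{N_t}{t}-\frac\gamma4\Bigr)\log t\ge c .
\end{equation}
If $\Prob(r_0=1)>0$, then the corresponding $\limsup$ is bounded by a deterministic constant.
\end{theorem}

The first limit says that $f(\rho)=\gamma/4$ for $|\rho-\frac12|<\delta$. It extends the theorem of \cite{Sl} to all $q\in[0,1)$. To our knowledge, the second bound in \eqref{eq:main} and the two theorems below are new already for the TASEP.

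\subsection*{The gap in stationary densities}
A flat segment of the flux does not by itself rule out homogeneous steady states. The second bound in \eqref{eq:main} does.

\begin{theorem}\label{th:gap}
Assume \eqref{eq:law}, and let $\delta$ be as in Theorem \ref{th:main}. For almost every $r$, every stationary measure of the process gives zero mass to $\Omega_\delta$. In particular, no stationary measure has density in $(\frac12-\delta,\frac12+\delta)$.
\end{theorem}

No translation invariance is assumed here. For example, start the process from the Bernoulli measure of density $1/2$. The density is conserved at all finite times. However, the weak limit points of the time averaged law are stationary, so none of them has density close to $1/2$.

\subsection*{The current on a ring}
The setting of \cite{TB} is a finite ring. Let $J_{L,k}$ be the stationary current of $k$ particles on $\Z/L\Z$ with rates $r_1,\dots,r_L$.

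\begin{theorem}\label{th:ring}
Assume \eqref{eq:law}. There exist $\delta,c>0$ such that, with probability tending to $1$ as $L\to\infty$,
$$
\frac\gamma4+\frac{c}{\log L}\le J_{L,k}\le\frac\gamma4+o(1)\qquad\text{for all $k$ with }\ \Bigl|\frac kL-\frac12\Bigr|\le\delta .
$$
If $\Prob(r_0=1)>0$, then $o(1)$ can be replaced by $C/\log L$.
\end{theorem}

\subsection*{The role of the symmetry}
Borodin-Bufetov \cite{BoBu}, extending a result of Amir-Angel-Valk\'o \cite{AAV}, proved that reversing the order of the swaps in a colored ASEP interchanges colors and positions. Their theorem allows arbitrary rates, so disorder does not destroy it. We use it to bound the height of a process with any initial condition by the heights of the time-reversed process with the step initial condition (Proposition \ref{prop:sym}). The bound is linear in exponential moments, and it can be iterated in time without loss.

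The gain is that the step initial condition has positivity properties which general ones lack. An extra swap always helps it, and two distant simultaneous swaps reinforce each other. From this we deduce that fast bonds are worth at least as much as extra running time, in an amount proportional to the distance from the initial step (Proposition \ref{prop:trade}). That comparison plays the role of Sly's argument, and it is related to the strict inequalities of van den Berg-Kesten \cite{BK} and Aizenman-Grimmett \cite{AG}. It leaves us with a homogeneous ASEP which is repeatedly pushed towards a wedge shape, and each push turns $t^{1/3}$ fluctuations into extra current.

\smallskip

Sections \ref{sec:sym}--\ref{sec:step} follow the order of this outline, and the three theorems are proved in Section \ref{sec:proofs}.

\section{Color-position symmetry: arbitrary initial conditions}\label{sec:sym}

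\subsection{Preliminaries}
We encode a configuration by a \emph{height function} $h$, defined up to a constant by $h(x)-h(x-1)=1-2\eta(x)$. A jump to the right across the bond $x$ raises $h(x)$ by $2$, so $h_t(0)-h_0(0)=2N_t$.

Place Poisson processes of right and left arrows on the bond $x$, with rates $r_x$ and $qr_x$. They act, respectively, by
\begin{equation}\label{eq:arrows}
h(x)\mapsto\min\bigl(h(x-1),h(x+1)\bigr)+1,\qquad h(x)\mapsto\max\bigl(h(x-1),h(x+1)\bigr)-1 .
\end{equation}
These maps are monotone and commute with adding constants. Hence an inequality $h\ge h'+\mathrm{const}$ is preserved when two processes use the same arrows. So is an inequality $\eta\ge\eta'$ between configurations.

Information spreads with finite speed. If all rates are at most $R$, then the trajectory of $h(y)$ up to time $t$ depends only on the arrows within distance $d$ of $y$, outside an event of probability at most $2\,\Prob(\mathrm{Poisson}(2Rt)\ge d)$.

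Let $h^y_t$ be the process started from the \emph{step} $h^y_0(x)=|x-y|$. It satisfies $h_t^y(x)\ge|x-y|$ at all times. We set
$$
G_t(y,x):=\E\, e^{-\theta h^y_t(x)},\qquad\text{where } 0<\theta\le\beta,\quad e^{-2\beta}:=\frac{1+q}2 .
$$
Note that $e^{-2\theta}>q$.

In the colored model the sites carry distinct integer colors. The \emph{asymmetric swap} $W_{x,p}$ exchanges the colors at $x$ and $x+1$ with probability $p$ if the left one is smaller, and with probability $qp$ otherwise. Declaring the colors $\le k$ to be particles and the others to be holes, we obtain the following action on configurations: $10\to01$ with probability $p$, and $01\to10$ with probability $qp$. We write $W_x:=W_{x,1/(1+q)}$. The ASEP is obtained by applying $W_x$ at the times of a Poisson process of rate $(1+q)r_x$.

\begin{symthm}[{\cite[Theorem 2.2]{BoBu}}]
Start with the color $x$ at the site $x$, for all $x$, and apply any finite sequence of asymmetric swaps. The resulting map from positions to colors has the same law as the map from colors to positions produced by the reversed sequence.
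\end{symthm}

\subsection{Reduction to the step initial condition}

\begin{proposition}\label{prop:sym}
For bounded rates and any deterministic initial condition $h_0$,
\begin{equation}\label{eq:sym}
\E\, e^{-\theta h_t(y)}\le\sum_{x\in\Z}G_t(y,x)\,e^{-\theta h_0(x)} .
\end{equation}
\end{proposition}

\begin{proof}
We first work on the sites $1,\dots,M$, with the heights at $0$ and $M$ frozen. By continuity we may assume that $q>0$. Let the initial configuration have $k$ particles, and normalize it by $h_0(0)=k$.

The function $h_0$ can be obtained from the step $g_0(x)=|x-k|$ by moves $10\to01$ at some bonds $z_1,\dots,z_m$. Denote the intermediate height functions by $g_1,\dots,g_m=h_0$. As in \cite[Section 5]{BoBu}, we regard these moves as swaps $W_{z_j,1}$ that precede the dynamics. In terms of the colored process,
$$
h_t(y)=k+y-2\,\#\{\text{colors}\le k\text{ at positions}\le y\}.
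$$
Passing to the inverse permutation interchanges $k$ and $y$ in this expression, and time reversal preserves the law of the Poisson clocks. Therefore, by the Symmetry Theorem, $h_t(y)$ has the same law as $h''(k)$, where $h''$ is obtained by applying $W_{z_m,1},\dots,W_{z_1,1}$, in this order, to $h':=h^y_t$.

For two height functions $g,h'$, put $S=g+h'$ and
$$
Q(g,h'):=q^{S(0)/2}+\gamma\sum_{x}q^{S(x)/2},
$$
where the sum is over the sites occupied in both configurations. We claim that
\begin{equation}\label{eq:Q}
\E\bigl[q^{h''(k)/2}\mid h'\bigr]=Q(h_0,h').
\end{equation}

For $g=g_0$ the sum telescopes, and $Q(g_0,h')=q^{h'(k)/2}$. Thus it is enough to check that $W_{z,1}$, acting on the second argument, maps $Q(g_{j-1},\cdot)$ to $Q(g_j,\cdot)$ when $z=z_j$. Only the terms $x=z,z+1$ matter. With $u=q^{S(z-1)/2}$, their sum is given by the following table, whose rows and columns list the occupations of these two sites:
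$$
\begin{array}{c|cccc}
 & h'=00 & h'=10 & h'=01 & h'=11\\ \hline
g=10 & 0 & u/q & 0 & u/q\\
g=01 & 0 & 0 & u & u/q
\end{array}
$$
The swap $W_{z,1}$ sends $10$ to $01$ with probability $1$, and $01$ to $10$ with probability $q$. So it turns the first row into the second one, which proves \eqref{eq:Q}.

Set $\theta'=2\theta/\log(1/q)\le1$. Conditionally on $h'$, Jensen's inequality gives
$$
\E\bigl[e^{-\theta h''(k)}\mid h'\bigr]\le Q(h_0,h')^{\theta'}\le\sum_{x=0}^M e^{-\theta(h_0(x)+h'(x))} .
$$
Averaging over $h'$ yields \eqref{eq:sym} on a segment.

Now let the segment grow to $\Z$, using Fatou's lemma on the left-hand side. On every segment we have $G_t(y,x)\le e^{-\theta|x-y|}$. On $\Z$ we also have $G_t(y,x)\ge e^{-r_xt}e^{-\theta|x-y|}$, since the bond $x$ may receive no right arrow. Hence either the right-hand side of \eqref{eq:sym} is infinite, or dominated convergence applies to it.
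\end{proof}

\begin{remark}
The function $Q$ is a duality function in the sense of Sch\"utz \cite{Sc}. Duality alone would give the single exponent $e^{-2\theta}=q$. We need $\theta\to0$, and this is where the identity in law is used. For the homogeneous ASEP, an approximate variational formula of a similar nature appears in \cite{ACH}.
\end{remark}

\section{Positivity for the step initial condition}\label{sec:pos}

In this section and the next one we work on a finite segment. Markov operators act on functions, and measures multiply them from the left, so time runs from left to right. Set
$$
D_x:=(1+q)(W_x-1),\qquad \cL_r:=\sum_x r_xD_x .
$$
Then $\cL_r$ is the generator of the ASEP.

A \emph{word} is a finite product of the operators $W_x$, and a \emph{mixture} is an average of words. The transition operator of an ASEP with any nonnegative, possibly time-dependent, rates is a mixture. Let $\delta_y$ be the unit mass at the step $|x-y|$. We call a measure $\mu$ and a function $V$ \emph{admissible} if
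$$
\mu=\delta_y\,\mathcal W,\qquad V=\mathcal W'\bigl(-e^{-\theta h(z)}\bigr)
$$
for some $y,z$ and some mixtures $\mathcal W,\mathcal W'$.

\begin{proposition}\label{prop:pos}
For admissible $\mu$ and $V$ we have
\begin{align}
\mu D_xV&\ge0\qquad\text{for all $x$},\label{eq:P1}\\
\mu D_xD_{x'}V&\ge0\qquad\text{whenever $|x-x'|\ge2$}.\label{eq:P2}
\end{align}
\end{proposition}

The first inequality is a case of the censoring inequality of Peres-Winkler \cite{PW}. The cones in the proof below come from the Temperley-Lieb basis, which was used in a similar way by Nachtergaele-Spitzer-Starr \cite{NSS}.

\begin{proof}
By linearity and continuity, we may assume that $\mathcal W,\mathcal W'$ are words and that $q>0$. Identify a string of zeros and ones with the unit mass at that configuration, and extend concatenation linearly. Introduce the signed blocks
$$
\partial:=01-10,\qquad \Delta:=0\partial1-q\,1\partial0 ,
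$$
of lengths $2$ and $4$. Let $\mathcal C_1$ be the convex cone generated by the strings that consist of one block $\partial$ and of plain letters $0,1$. Let $\mathcal C_2$ be generated by the strings that consist of plain letters and either two blocks $\partial$ or one block $\Delta$.

\textit{Step 1: both cones are preserved by right multiplication by $W_x$.} If the bond $x$ joins two plain letters, they are replaced by a convex combination of pairs of plain letters. If it lies inside a block $\partial$, or is the middle bond of $\Delta$, the string is annihilated.

In the other cases we write $W_x=1+D_x/(1+q)$ and use $(10)D=\partial$, $(01)D=-q\partial$, $(00)D=(11)D=0$. On a bond between two blocks, $D$ acts by
\begin{gather*}
\partial0\mapsto0\partial,\qquad \partial1\mapsto q\,1\partial,\qquad 0\partial\mapsto q\,\partial0,\qquad 1\partial\mapsto\partial1,\qquad\partial\partial\mapsto\Delta,\\
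\Delta0\mapsto0\partial\partial,\qquad\Delta1\mapsto q^2\,1\partial\partial,\qquad0\Delta\mapsto q^2\,\partial\partial0,\qquad1\Delta\mapsto\partial\partial1 .
\end{gather*}
On the first or the third bond of $\Delta$ it gives $q\,\partial\partial$. All coefficients are nonnegative, as required.

\textit{Step 2: functions of one height.} Let us evaluate the generating strings on a function $\psi(h(z))$. The result is zero if the string has a $\partial$, possibly the one inside $\Delta$, at a bond other than $z$. The remaining generators of $\mathcal C_1$ and $\mathcal C_2$ give, respectively,
$$
\psi(m+2)-\psi(m)\qquad\text{and}\qquad\bigl(\psi(m+4)-\psi(m+2)\bigr)-q\bigl(\psi(m+2)-\psi(m)\bigr),
$$
where $m$ is a possible value of $h(z)$. For $\psi(m)=-e^{-\theta m}$ both expressions are nonnegative. By Step 1, $V$ is nonnegative on $\mathcal C_1$ and on $\mathcal C_2$.

\textit{Step 3: the measure.} Let $\pi$ be the measure whose weight is multiplied by $1/q$ under each move $10\to01$. Every $W_x$ is reversible with respect to $\pi$. So the density $\varphi=\mu/\pi$ is obtained by applying the reversed word to a positive multiple of the indicator of the step.

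This indicator equals $\psi(h(y))$ with $\psi(m)=\mathbf 1_{m=0}$, and the possible values of $h(y)$ are nonnegative. For this $\psi$, the first expression of Step 2 is $\le0$ and the second one is $\ge0$. Hence $\varphi\le0$ on $\mathcal C_1$ and $\varphi\ge0$ on $\mathcal C_2$.

The coefficient of a string $a\partial b$ in $\mu D_x$ is
$$
\mu(a10b)-q\mu(a01b)=-\pi(a10b)\,\varphi(a\partial b)\ge0 .
$$
In the same way, the coefficient of $a\partial b\partial c$ in $\mu D_xD_{x'}$ is $\pi(a10b10c)\,\varphi(a\partial b\partial c)\ge0$. Thus $\mu D_x\in\mathcal C_1$ and $\mu D_xD_{x'}\in\mathcal C_2$. Together with Step 2, this completes the proof.
\end{proof}

For two operators we write $X\succeq X'$ if $\mu XV\ge\mu X'V$ for all admissible $\mu,V$. This relation is preserved under multiplication by mixtures on either side. By \eqref{eq:P1} and Duhamel's formula, increasing the rates or the running time of an ASEP increases its transition operator in this order. In particular, $G_t(y,x)$ is nonincreasing in $t$ and in every rate.

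\section{Fast bonds and extra running time}\label{sec:trade}

Fix $\eps\in(0,1]$ and a set $F$ of bonds, which we call \emph{fast}. Let $a_x\ge0$ be numbers such that
\begin{equation}\label{eq:a}
|a_{x+1}-a_x|\le\frac{\eps}{200}\,\mathbf 1_{\{x\in F,\ x+1\in F\}} .
\end{equation}
For $\sigma\in[0,1]$ and a fixed $s>0$, set
$$
r^\sigma_x:=1+\sigma\eps\mathbf 1_{x\in F},\qquad \cL^\sigma:=\cL_{r^\sigma},\qquad
P^\sigma:=\int_0^\infty w(t)\,e^{t\cL^\sigma}dt,\qquad w(t):=e^{s-t}\mathbf 1_{t\ge s}.
$$
Thus $P^\sigma$ runs the ASEP with rates $r^\sigma$ for the time $s$ plus an independent standard exponential time. Let $U(\sigma_0,\sigma_1)$ be the transition operator over $[\sigma_0,\sigma_1]$ of the ASEP whose generator at time $\sigma$ is
$$
A^\sigma:=\sum_xa_xr_x^\sigma D_x .
$$

The next statement allows us to move $U$ forward in time through $P$, at the price of slowing down the fast bonds.

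\begin{proposition}\label{prop:trade}
For $0\le\sigma_0\le\sigma_1\le1$ we have
$$
U(\sigma_0,\sigma_1)\,P^{\sigma_1}\succeq P^{\sigma_0}\,U(\sigma_0,\sigma_1).
$$
\end{proposition}

\begin{proof}
Take admissible $\mu_0,V_0$. We will show that
$$
\Theta(\sigma):=\mu_0\,U(\sigma_0,\sigma)\,P^\sigma\,U(\sigma,\sigma_1)\,V_0
$$
is nondecreasing. Fix $\sigma$, and write $\cL=\cL^\sigma$, $r=r^\sigma$, $\mu=\mu_0U(\sigma_0,\sigma)$, $V=U(\sigma,\sigma_1)V_0$. For an operator $X$, put
$$
\langle X\rangle:=\int_0^\infty\!\!\int_0^\infty w(u+u')\,\mu\, e^{u\cL}Xe^{u'\cL}\,V\,du\,du' .
$$
Duhamel's formula, applied to $\partial_\sigma P^\sigma$ and to the commutator $[A^\sigma,P^\sigma]$, gives
\begin{equation}\label{eq:der}
\Theta'(\sigma)=\eps\sum_{x\in F}\langle D_x\rangle+\sum_x(a_x-a_{x+1})\,r_xr_{x+1}\,\bigl\langle[D_x,D_{x+1}]\bigr\rangle .
\end{equation}
Here we used that $D_x$ and $D_{x'}$ commute for $|x-x'|\ge2$. By \eqref{eq:P1}, all the numbers $\langle D_x\rangle$ and $\langle W_zD_x\rangle$ are nonnegative. We claim that
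\begin{equation}\label{eq:surgery}
\langle W_zD_x\rangle\le13\,\langle D_x\rangle,\qquad z=x\pm1 .
\end{equation}

Let $\cL'$ be the generator $\cL$ with the bonds $x-1,x,x+1$ removed. The swaps at these three bonds occur with total rate at most $12$, and those at $z$ occur with rate at least $1$. Decompose $e^{u\cL}$ according to the last swap at one of the three bonds, and keep only the case when this swap is at $z$. The discarded terms are nonnegative by \eqref{eq:P1}. Therefore, for any admissible $V'$,
$$
\mu\, e^{u\cL}D_xV'\ge\int_0^ue^{-12v}\,\mu\, e^{(u-v)\cL}\,W_z\,e^{v\cL'}D_xV'\,dv .
$$
By \eqref{eq:P2}, the function $v\mapsto\mu'e^{v\cL'}D_xV'$ is nondecreasing for every admissible $\mu'$. So the inequality remains true if we delete the factor $e^{v\cL'}$. Now take $V'=e^{u'\cL}V$, integrate against $w(u+u')$, and use $w(t+v)\ge e^{-v}w(t)$. We obtain
$$
\langle D_x\rangle\ge\int_0^\infty e^{-13v}dv\cdot\langle W_zD_x\rangle,
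$$
which is \eqref{eq:surgery}.

Since $D_zD_x=(1+q)(W_zD_x-D_x)$, it follows that $|\langle D_zD_x\rangle|\le24\langle D_x\rangle$. Also $r_xr_{x+1}\le4$. By \eqref{eq:a}, the second sum in \eqref{eq:der} is at most
$$
4\cdot24\cdot\frac{\eps}{200}\cdot2\sum_{x\in F}\langle D_x\rangle
$$
in absolute value. Hence $\Theta'\ge0$.
\end{proof}

Assume in addition that $a_y=0$, and write $A:=A^0=\sum_xa_xD_x$. The step at $y$ can change only at the bond $y$, so $\delta_yU(0,1)=\delta_y$. Fix $n\ge1$ and let $\sigma_i=i/(2n)$. Proposition \ref{prop:trade} and monotonicity in the rates give
$$
U(\sigma_i,1)\,P^1\succeq P^{\sigma_i}\,U(\sigma_i,\sigma_{i+1})\,U(\sigma_{i+1},1)\succeq e^{s\cL^0}e^{A/(2n)}\,U(\sigma_{i+1},1).
$$
We apply this for $i=0,\dots,n-1$ and then use $U(1/2,1)\succeq e^{A/2}$. The result is that, for every admissible $V$,
\begin{equation}\label{eq:chain}
\delta_y\,(P^1)^n\,V\ge\delta_y\bigl(e^{s\cL^0}e^{A/(2n)}\bigr)^n e^{A/2}\,V .
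\end{equation}
The right-hand side describes a \emph{homogeneous} ASEP which is interrupted $n$ times by extra updates with rates proportional to $a_x$, and which receives one more large portion of such updates at the end.

Inequality \eqref{eq:chain} with $V=-e^{-\theta h(x)}$ extends to $\Z$. Indeed, the rates grow at most linearly, so a process started from a step changes only finitely many sites in finite time. It therefore coincides with the process on a large enough segment.

\section{The step initial condition in a regular environment}\label{sec:step}

\subsection{Two estimates}
We need one estimate for each of the two kinds of factors in \eqref{eq:chain}.

The first one relies on a theorem of Aggarwal \cite{A}. Let $\bar h_s$ be the homogeneous ASEP started from the Bernoulli measure of density $1/2$, with $\bar h_0(0)=0$. Then $s^{-1/3}(\bar h_s(0)-\gamma s/2)$ converges in law to a nonzero multiple of the Baik-Rains distribution, which is centered and nondegenerate. All we use is that, for some $c_0>0$ and all large $s$,
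\begin{equation}\label{eq:BR}
\Prob\bigl(\bar h_s(0)\ge\gamma s/2+c_0s^{1/3}\bigr)\ge c_0 .
\end{equation}

\begin{lemma}\label{lem:run}
There exist $v_0,K,c_1>0$, depending only on $q$, such that the following holds for all large $s$. Set
$$
v=v_0s^{-1/3},\qquad\theta=\frac12\log\frac{1+v}{1-v},\qquad\la=Ks^{-1/3}.
$$
If the homogeneous ASEP starts from a height function with $h_0(x)\ge\la|x|$ for all $x$, then
$$
\E\exp\Bigl(-\theta\inf_x\bigl(h_s(x)+\la|x|\bigr)\Bigr)\le\exp\bigl(-\theta\gamma s/2-c_1\bigr).
$$
\end{lemma}

\begin{proof}
Let $\nu$ be the product measure with density $\rho_-=(1+v)/2$ on the sites $x\le0$ and density $\rho_+=(1-v)/2$ on the sites $x\ge1$. Let $\hat h_t$ be the process started from $\nu$, with $\hat h_0(0)=0$. We have
\begin{equation}\label{eq:EJS}
\E\,e^{-2\theta\hat h_s(0)}=e^{-\gamma vs}.
\end{equation}
This is the ASEP form of an identity of Rains and Emrah-Janjigian-Sepp\"al\"ainen, cf.\ \cite{EJS,LS}. For completeness we check it.

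Restrict the process to $[-M,M]$. Let particles enter at $-M$ with rate $\gamma\rho_-$ and exit at $M$ with rate $\gamma(1-\rho_+)$. Weight the right and left jumps across the bond $0$ by $e^{-4\theta}$ and $e^{4\theta}$, respectively, and note that $e^{4\theta}=\frac{\rho_-(1-\rho_+)}{\rho_+(1-\rho_-)}$. Apply the weighted generator to $\nu$ and divide by $\nu(\eta)$. Each bond $x$, including $x=0$, contributes $\gamma(\eta(x+1)-\eta(x))$. The two boundaries contribute $\gamma(\eta(-M)-\rho_-)$ and $\gamma(\rho_+-\eta(M))$. The total is the constant $-\gamma v$, so \eqref{eq:EJS} follows on letting $M\to\infty$.

Put $X:=\exp(-\theta(\hat h_s(0)-\gamma s/2))$. For large $s$ we have $v\le\theta\le v+v^3$, and \eqref{eq:EJS} gives $\E X^2\le e^{v_0^3}$. We can couple the initial conditions so that $\hat h\ge\bar h$. Then \eqref{eq:BR} implies $\E(X-1)^2\ge c_0(1-e^{-c_0v_0})^2$. Therefore
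$$
2\,\E X=1+\E X^2-\E(X-1)^2\le1+e^{v_0^3}-c_0(1-e^{-c_0v_0})^2 .
$$
We fix $v_0$ so small that $\E X\le1-2c_1$ for some $c_1>0$, and $\E X^2\le4$.

Next, take $K\ge2v_0$ and consider
$$
\Sigma_0:=\sup_x\bigl(\hat h_0(x)-\la|x|\bigr),\qquad\Sigma_1:=\sup_x\bigl(\hat h_s(0)-\hat h_s(x)-\la|x|\bigr).
$$
At all times, the configuration of $\hat h$ lies between two Bernoulli configurations of densities $\rho_+$ and $\rho_-$. So, on each side of the origin, both $\hat h_0(x)$ and $\hat h_s(0)-\hat h_s(x)$ are bounded above by a random walk with steps $\pm1$ of mean $v\le\la/2$. The exponential maximal inequality gives $\Prob(\Sigma_i\ge u)\le2e^{-\la u}$ for $i=0,1$.

We have $h_0\ge\hat h_0-\Sigma_0$, and hence $h_s(x)+\la|x|\ge\hat h_s(0)-\Sigma_0-\Sigma_1$ for all $x$. Finally,
$$
\E\bigl[Xe^{\theta(\Sigma_0+\Sigma_1)}\bigr]\le1-2c_1+2\,\bigl\|e^{\theta(\Sigma_0+\Sigma_1)}-1\bigr\|_{L^2}.
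$$
Since $\la/\theta\ge K/(2v_0)$, the right-hand side is at most $1-c_1\le e^{-c_1}$ when $K$ is large.
\end{proof}

The second estimate is elementary and uses G\"artner's transform \cite{G}.

\begin{lemma}\label{lem:push}
There exist $\kappa,\la_0\in(0,1/4)$, depending only on $q$, with the following property. Let $\la\in[0,\la_0]$, and let $b_x\ge0$ satisfy $|b_{x+1}-b_x|\le\la_0$. Let $h_0$ differ from $|x|$ at finitely many points, and assume that $h_0(x)\ge m-\la|x|$ for all $x$. Then the ASEP with rates $b_x$ satisfies, at time $1$,
$$
\E\,e^{-\beta h_1(x)}\le\exp\bigl(-\beta(m-\la|x|+\kappa b_x)\bigr).
$$
\end{lemma}

\begin{proof}
Let $Z(x)=e^{-\beta h(x)}$ and $\bar q=e^{-2\beta}\in(q,1)$. Checking the four local configurations, we see that
$$
D_xZ(x)\le\sqrt{\bar q}\,\bigl(Z(x-1)+Z(x+1)\bigr)-(1+\bar q)Z(x).
$$
Choose $\kappa,\la_0$ so small that $2\sqrt{\bar q}\,e^{2\beta\la_0}-(1+\bar q)\le-\beta\kappa$. Consider the linear equation
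$$
\partial_t\zeta(x)=b_x\bigl[\sqrt{\bar q}\,(\zeta(x-1)+\zeta(x+1))-(1+\bar q)\zeta(x)\bigr],\qquad 0\le t\le1 .
$$
The function $\E Z_t(x)$ is its subsolution. The function $\exp(-\beta(m-\la|x|+\kappa tb_x))$ is its supersolution, because its values at neighboring points differ by a factor of at most $e^{2\beta\la_0}$.

On a large segment $[-M,M]$, the supersolution dominates at time $0$. It also dominates at the endpoints, where $Z=e^{-\beta M}$. The maximum principle and the limit $M\to\infty$ give the claim.
\end{proof}

\subsection{The main estimate}
Fix $\eps,\alpha\in(0,1]$. We say that bounded rates $r_x\ge1$ are \emph{$\ell$-regular} if every interval of $\ell$ consecutive integers contains at least $\alpha\ell$ points $x$ with $\min(r_x,r_{x+1})\ge1+\eps$.

\begin{proposition}\label{prop:step}
There exist $\delta,c_2>0$, depending only on $q,\eps,\alpha$, such that the following holds. For every large $\ell$ there are $\theta\asymp\ell^{-1/2}$ and $\tau\asymp\ell^2$ such that, for all $\ell$-regular rates and all $y$,
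\begin{equation}\label{eq:step}
\sum_xG_\tau(y,x)\,e^{2\delta\theta|x-y|}\le\exp\Bigl(-\theta\tau\Bigl(\frac\gamma2+\frac{c_2}\ell\Bigr)\Bigr).
\end{equation}
\end{proposition}

\begin{proof}
We may take $y=0$. Let $F=\{x:r_x\ge1+\eps\}$. By monotonicity in the rates, we may replace $r_x$ by $1+\eps\mathbf 1_{x\in F}$.

Put $\eps_1=\min(\eps/200,\la_0)$. Let $a_x$ be $\eps_1$ times the number of pairs $\{z,z+1\}\subset F$ that lie in the closed interval with endpoints $0$ and $x$. Then \eqref{eq:a} holds and $a_0=0$. By regularity,
\begin{equation}\label{eq:agrow}
\frac{\kappa a_x}2\ge\delta_0\,(|x|-\ell)_+,\qquad\delta_0:=\frac{\kappa\eps_1\alpha}2 .
\end{equation}

Set $s=(B\ell)^{3/2}$, and take $\theta,\la$ from Lemma \ref{lem:run}. As $\ell\to\infty$, we have $\theta\la\ell\to v_0K/B$. We fix $B$ so large that $3\theta\la\ell\le c_1/4$ for large $\ell$. Finally, let
$$
n:=\Bigl\lfloor\frac{\delta_0}{3\la}\Bigr\rfloor\asymp\ell^{1/2},\qquad\tau:=n(s+2)\asymp\ell^2 .
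$$

Consider the process on the right-hand side of \eqref{eq:chain}. Let $Y_i$ be the value of $\min_x(h(x)-\la|x|)$ after $i$ factors $e^{s\cL^0}e^{A/(2n)}$, so that $Y_0=0$. Let $Y'_i$ be the value of $\min_x(h(x)+\la|x|)$ after the next factor $e^{s\cL^0}$. Lemma \ref{lem:run} and the Markov property give
$$
\E\,e^{-\theta Y_i'}\le e^{-\theta\gamma s/2-c_1}\,\E\,e^{-\theta Y_i}.
$$

Now condition on the state at that moment, and apply Lemma \ref{lem:push} with $b_x=a_x/(2n)$ and $m=Y'_i$. By \eqref{eq:agrow} we have $\kappa b_x\ge3\la(|x|-\ell)$. Bounding a maximum by a sum, we see that the conditional expectation of $e^{-\beta Y_{i+1}}$ is at most
$$
e^{-\beta Y_i'+3\beta\la\ell}\sum_xe^{-\beta\la|x|}.
$$
The last sum is $O(s^{1/3})$. Jensen's inequality with the exponent $\theta/\beta$ then yields
$$
\E\,e^{-\theta Y_{i+1}}\le\exp\bigl(3\theta\la\ell+O(\theta\log s)\bigr)\,\E\,e^{-\theta Y_i'} .
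$$
Combining these two bounds $n$ times, we get
$$
\E\,e^{-\theta Y_n}\le\exp\bigl(-\theta\gamma ns/2-\tfrac34c_1n+o(n)\bigr).
$$

For the last factor $e^{A/2}$ we use Lemma \ref{lem:push} with $\la=0$, $m=Y_n$, $b_x=a_x/2$, and again Jensen's inequality. The final height function satisfies
$$
\E\,e^{-\theta h(x)}\le e^{-\theta\delta_0(|x|-\ell)}\,\E\,e^{-\theta Y_n},
$$
and here $\theta\delta_0\ell\le3\theta\la\ell(n+1)\le c_1(n+1)/4$.

The operator $(P^1)^n$ runs the process for a random time with mean $ns+n$ which is at least $ns$. This time is at most $\tau$ with probability at least $1/2$. Since $G_t$ is nonincreasing in $t$, inequality \eqref{eq:chain} gives $G_\tau(0,x)\le2\,\E\,e^{-\theta h(x)}$. Also $\theta(\tau-ns)=o(n)$. Therefore
$$
G_\tau(0,x)\le\exp\bigl(-\theta\gamma\tau/2-\tfrac12c_1n+o(n)-\theta\delta_0|x|\bigr),
$$
uniformly in $x$ and in the rates.

Take $\delta=\delta_0/4$. Summation over $x$ costs a factor $O(1/\theta)=e^{o(n)}$. Thus the left-hand side of \eqref{eq:step} is at most $\exp(-\theta\gamma\tau/2-c_1n/3)$ for large $\ell$. It remains to note that $n/(\theta\tau)=1/(\theta(s+2))\asymp1/\ell$.
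\end{proof}

\section{Random bond rates}\label{sec:proofs}

Assume \eqref{eq:law}. Choose $\eps\in(0,1]$ with $p:=\Prob(r_0\ge1+\eps)>0$, set $\alpha=p^2/2$, and take $\delta,c_2$ from Proposition \ref{prop:step}. The events $\{\min(r_x,r_{x+1})\ge1+\eps\}$ are $1$-dependent. So a given interval violates $\ell$-regularity with probability at most $2e^{-c\ell}$, for some $c>0$.

\subsection{The lower bound}
Suppose first that the rates are $\ell$-regular and that
\begin{equation}\label{eq:cone}
h_0(x)\ge-2\delta|x|-C_0\qquad\text{for all }x .
\end{equation}
Propositions \ref{prop:sym} and \ref{prop:step}, the Markov property, and the inequality $|x|\le|y|+|x-y|$ show by induction that
\begin{equation}\label{eq:iter}
\E\,e^{-\theta h_t(y)}\le\exp\Bigl(\theta C_0+2\delta\theta|y|-\theta t\Bigl(\frac\gamma2+\frac{c_2}\ell\Bigr)\Bigr),\qquad t\in\tau\Z_{\ge0}.
\end{equation}
Every configuration from $\Omega_\delta$ satisfies \eqref{eq:cone} with some $C_0$.

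Now let $T$ run over the powers of $2$, and put $\ell=\lceil C_1\log T\rceil$ with $C_1$ large. For $|x|>T^2$, replace $r_x$ by $\max(r_x,1+\eps)$. By the Borel-Cantelli lemma, for almost every $r$ the modified rates are $\ell$-regular for all large $T$. By the finite speed of propagation, the modification does not affect $h_t(0)$ for $t\le2T$, outside an event of probability $O(e^{-T})$.

By \eqref{eq:iter} and Markov's inequality, the probability that
$$
h_t(0)<\frac{\gamma t}2+\frac{c_2t}{2\ell}
$$
for some multiple $t$ of $\tau$ in $[T/2,2T]$ is $O(e^{-\sqrt T})$. Between consecutive multiples of $\tau$, the height $h_t(0)$ changes by at most twice the number of arrows at the bond $0$. All these numbers are at most $\sqrt T$, outside an event of probability $O(1/T)$. The Borel-Cantelli lemma now gives the second statement in \eqref{eq:main}.

\subsection{The upper bound}
Let $\eps'\ge0$ be such that $\Prob(r_0\le1+\eps')>0$. Suppose that the bonds $z,\dots,z+\ell$ all have rates at most $1+\eps'$.

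We compare the process with the open ASEP on the sites $z+1,\dots,z+\ell$ in which right jumps, entrances on the left, and exits on the right have rate $1+\eps'$, while left jumps in the bulk have rate $q$. It is obtained by adding right arrows, deleting left arrows, and dropping the outer neighbor from the minimum in \eqref{eq:arrows} at the two end bonds. Each of these changes can only raise the heights on $[z,z+\ell]$.

The stationary current $j_\ell$ of this open ASEP is known exactly \cite{Sa,BECE}. With $q'=q/(1+\eps')$, it equals $(1+\eps')Z_{\ell-1}/Z_\ell$, where
$$
Z_\ell=\int_0^\pi\Bigl(\frac{2+2\cos\phi}{1-q'}\Bigr)^\ell\,\biggl|\frac{(e^{2i\phi};q')_\infty}{(-q'e^{i\phi};q')_\infty^2}\biggr|^2d\phi .
$$
The weight in this integral is comparable to $\sin^2\phi$, and hence
\begin{equation}\label{eq:open}
j_\ell=\frac{\gamma+\eps'}4+O(1/\ell).
\end{equation}

Cut time into blocks of length $\ell^2$. At the beginning of each block, start the open ASEP from an independent stationary configuration, and place its height at $z$ exactly $2\ell$ above that of our process. It then dominates our process on $[z,z+\ell]$ throughout the block. So the increments of $h(z)$ over the blocks are bounded by i.i.d.\ random variables with mean $2j_\ell\ell^2+2\ell$ and variance $O(\ell^4)$.

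For a small $c>0$ and almost every $r$, such a stretch with $\ell=\lfloor c\log T\rfloor$ exists in $[0,\sqrt T]$ for all large dyadic $T$. Recall that $|h_t(0)-h_t(z)|\le|z|$. We use Kolmogorov's maximal inequality, and we treat the times inside a block as before. With probability $1-O(\ell^2T^{-1/2})$, we get
$$
N_t\le\bigl(j_\ell+1/\ell\bigr)\,t+T^{3/4}\qquad\text{for all }t\in[T,2T].
$$
By \eqref{eq:open} and the Borel-Cantelli lemma, $\limsup N_t/t\le(\gamma+\eps')/4$ almost surely. Letting $\eps'\downarrow0$ and using the lower bound, we obtain the first statement in \eqref{eq:main}. If $\Prob(r_0=1)>0$, we can take $\eps'=0$, and this gives the last claim. Theorem \ref{th:main} is proved.

\subsection{Stationary measures}
We use the following theorem of Kesten \cite{Ke}. If $S_n$ are the partial sums of a stationary sequence, then $\liminf S_n/n>0$ almost everywhere on the event $\{S_n\to\infty\}$.

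\begin{proof}[Proof of Theorem \ref{th:gap}]
Fix $r$ for which Theorem \ref{th:main} holds, and start the process from a stationary measure. Then $S_n:=N_n-\gamma n/4$ has stationary increments. On the event that the initial configuration lies in $\Omega_\delta$, \eqref{eq:main} shows that $S_n\to\infty$ and $S_n/n\to0$ almost surely. By Kesten's theorem, this event has probability zero.
\end{proof}

\subsection{The ring}

\begin{proof}[Proof of Theorem \ref{th:ring}]
Extend the rates, the arrows, and the configuration periodically to $\Z$. The height function satisfies $h(x+L)=h(x)+L-2k$, so \eqref{eq:cone} holds with $C_0$ depending on $L$. With probability tending to $1$, the periodic rates are $\ell$-regular for $\ell=\lceil C_1\log L\rceil$.

Fix $y$. Couple the periodic process with the ASEP on $\Z$ that has the same rates and the same initial heights, using common arrows within distance $L/3$ of $y$. The two heights at $y$ agree at time $\tau=O(\log^2L)$, outside an event of probability $e^{-\omega L}$, where $\omega\to\infty$ as $L\to\infty$. On that event, the height at $y$ drops by at most twice the number of arrows at the bond $y$. By the Cauchy-Schwarz inequality and Proposition \ref{prop:sym}, the periodic process satisfies
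$$
\E\,e^{-\theta h_\tau(y)}\le\sum_xG_\tau(y,x)\,e^{-\theta h_0(x)}+e^{-L}e^{-\theta h_0(y)}
$$
for large $L$ and every initial configuration.

The extra term is negligible in comparison with the right-hand side of \eqref{eq:step}. So \eqref{eq:iter} holds on the ring, with $c_2/2$ in place of $c_2$. Applying Jensen's inequality and letting $t\to\infty$, we obtain $J_{L,k}\ge\gamma/4+c_2/(4\ell)$.

For the upper bound, fix $\eps'$ as above. With probability tending to $1$, the ring contains a stretch of $\lfloor c\log L\rfloor+1$ bonds with rates at most $1+\eps'$. The comparison with the open ASEP bounds $J_{L,k}$ by its stationary current, and \eqref{eq:open} completes the proof.
\end{proof}

\begin{remark}
The interval $(\frac12-\delta,\frac12+\delta)$ that we obtain is not optimal. We expect Theorems \ref{th:main}--\ref{th:ring} to hold in the whole interior of the flat segment, but we do not prove this. We also do not identify the constant in front of $1/\log t$. The ratio $q$ of the left and right rates must be the same for all bonds in our argument, since the Symmetry Theorem requires it.
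\end{remark}

\end{document}
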